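# A Decentralized Parallel Algorithm for Computing Arrow–Debreu Equilibria in Õ(1/ε) Rounds

Claude

*Autonomous unpublished manuscript*

## Abstract

In an exchange economy, traders sell their endowments and spend the proceeds on goods they prefer. A basic question is how quickly equilibrium prices can be found when each trader communicates only with the markets in which she trades. Fast dynamics are known for Fisher markets, where budgets are fixed. For exchange economies, the existing decentralized methods either converge asymptotically or have bounds that grow polynomially with the size of the economy, even for linear utilities. The obstacle is that incomes move with prices, while demand may be discontinuous or exhibit complementarities. We give a **deterministic decentralized algorithm that finds an $\varepsilon$-equilibrium in $O(\varepsilon^{-1}\log^4(N/\varepsilon))$ rounds** in an economy with $O(N)$ traders and goods. It handles any mixture of CES utilities with exponents in $[-1,1]$, including linear and Cobb–Douglas utilities. Its guarantee holds for every trader and every good, and its round count is independent of the utility coefficients and endowments. The algorithm combines an optimistic price forecast with polylogarithmically many rounds of local negotiation per iteration. We also prove that $\Omega(\varepsilon^{-1}\log(\varepsilon N))$ rounds are necessary, which determines the round complexity up to logarithmic factors.

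## 1 Introduction

The Arrow–Debreu theorem [2] establishes the existence of equilibrium prices, but it does not explain how a market reaches them. Continuous-time price adjustment converges when goods are gross substitutes [3]. The algorithmic version of the question asks for a discrete process that uses local information and needs few rounds, even in a very large economy.

For Fisher markets there are many such processes [15–18]. Much less is known when incomes depend on prices. Discrete tâtonnement [4] and auctions [7, 8] have bounds polynomial in the size of the economy. Proportional response converges asymptotically [9, 10]. All of these results for exchange economies require gross substitutes. To our knowledge, no polylogarithmic round bound was available for general linear exchange economies, even at constant accuracy.

We consider $n$ traders and $m$ divisible goods. Trader $i$ owns $w_{ij}\ge0$ units of good $j$, with $\sum_iw_{ij}=1$. Her utility $u_i$ depends on a nonempty set $J_i$ of goods and is homogeneous of degree one. An **$\varepsilon$-equilibrium** consists of prices $p>0$ and bundles $x_i\ge0$ such that, for all $i$ and $j$,

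$$
\sum_i x_{ij}\le1,\qquad \langle p,x_i\rangle\le\langle p,w_i\rangle,\qquad u_i(x_i)\ge(1-\varepsilon)\max_{\langle p,x\rangle\le\langle p,w_i\rangle}u_i(x). \tag{1}
$$

Up to rescaling the bundles, this is the weak approximate equilibrium of [4]. Each trader spends at least a $1-\varepsilon$ fraction of her income, so unsold goods carry at most an $\varepsilon$ fraction of the total value.

Our starting point is an idea that Liu et al. [1] used for decentralized GAN training. They take a centralized optimistic method, whose analysis rests on a Minty inequality, and insert logarithmically many communication rounds into each iteration. The network then follows the centralized method closely enough for the analysis to survive. Their theorem does not apply to markets, because demand is neither bounded nor Lipschitz. We carry the idea over by changing the geometry and replacing gossip with a local negotiation. The results are as follows.

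- We design Decentralized Optimistic Price Adjustment (DOPA) and prove that it computes an $\varepsilon$-equilibrium in $O(\varepsilon^{-1}\log^4((n+m)/\varepsilon))$ rounds. Each message is one number. No connectivity assumption, lower bound on prices or upper bound on elasticity is needed.
- For CES utilities with exponents in $[-1,1]$, every local step has a closed form. This gives a parallel algorithm with depth $\tilde O(1/\varepsilon)$ and work $\tilde O(1/\varepsilon)$ times the input size.
- We prove a lower bound of $\Omega(\varepsilon^{-1}\log(\varepsilon n))$ rounds. It holds for linear utilities, randomized algorithms and messages of unlimited size.

## 2 Related Work

**Centralized Equilibrium Computation.** Linear exchange economies can be solved exactly in polynomial time [11], and even in strongly polynomial time [12]. The approximation scheme of [13] has running time proportional to $1/\varepsilon$, with superlinear dependence on the input size. Centrally coordinated ascending prices handle gross substitutes [14].

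Codenotti, McCune, Penumatcha and Varadarajan [5] gave convex programs for CES economies, including those with all exponents in $[-1,0)$. They use powers of prices as variables, and our use of square roots follows them. For each fixed rational exponent below $-1$, approximating an equilibrium is PPAD-hard [6]. Our subproblems are variants of Eisenberg's program [25]. Repeatedly solving a fixed-budget market and updating incomes was proposed in [26].

**Decentralized Market Dynamics.** Rates for tâtonnement and proportional response in Fisher markets appear in [15–18], and recently for chores in [19]. These analyses use fixed budgets.

The closest work on exchange economies is [4, 7–10, 20]. Brânzei, Devanur and Rabani [9] prove convergence of a lazy proportional response for linear utilities, and [10] extends this to gross substitutes. Goktas and Greenwald [20] apply mirror extragradient to price adjustment under the Minty condition. Their rate for such economies is polynomial and depends on bounds on demand and elasticity.

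We borrow three devices from this literature: a small perturbation that keeps prices away from zero [4], individual prices close to the posted price [7, 8], and laziness [9].

**Optimistic Methods and Local Algorithms.** Optimistic updates go back to Popov [21]. The form of our extrapolation, and the cross term in our potential, are those of the primal–dual method of Chambolle and Pock [22]. Squared $\ell_k$ norms with logarithmic $k$ are standard in mirror descent [30]. Our negotiation is a form of generalized iterative scaling [23], and our lower bound uses indistinguishable neighborhoods, as in [29].

Diakonikolas and Kornowski [24] recently obtained width-independent parallel solvers with $1/\varepsilon$ dependence for packing and covering linear programs. We obtain this dependence for market equilibrium.

## 3 Preliminaries and Notations

We write $\|\cdot\|$ for the Euclidean norm. Products, quotients and powers of vectors are taken coordinatewise. Vectors belonging to trader $i$ are indexed by $J_i$ and padded with zeros when necessary.

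An *index* is a continuous, concave, nondecreasing function on a nonnegative orthant that is homogeneous of degree one and positive on positive vectors. Its *polar* is

$$h^\circ(g)=\inf_{z>0}\frac{\langle g,z\rangle}{h(z)}.$$

If $u_i$ is an index, then $P_i=u_i^\circ$ is the cost of one unit of utility, and the maximum in (1) equals $\langle p,w_i\rangle/P_i(p)$. We work with *root prices* $s=\sqrt p$ and define

$$\phi_i(s)=\sqrt{P_i(s^2)},\qquad \psi_i=\phi_i^\circ .$$

Call an index $h$ *geometrically concave* if $\ell\mapsto\ln h(e^\ell)$ is concave and lies below an affine function whose slopes are all positive.

**Assumption 1.** For every trader $i$:

(i) $u_i$ and $\phi_i$ are indices.

(ii) Either $\phi_i$ is geometrically concave, in which case we put $i\in\mathcal S$, or $\psi_i$ is, in which case we put $i\in\mathcal C$. If both hold, either choice is allowed.

**Remark.** A CES function with exponent $\rho\in[-\infty,1]$ has the form

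$$\Big(\sum_j\alpha_j(\beta_jz_j)^\rho\Big)^{1/\rho},\qquad \alpha_j,\beta_j>0,\quad\sum_j\alpha_j=1,$$

with the usual limits at $0$ and $-\infty$. By the reverse Hölder inequality, its polar is CES with exponent $\rho/(\rho-1)$, weights $\alpha_j$ and coefficients $1/(\alpha_j\beta_j)$. Here the exponents $1$ and $-\infty$ correspond to each other.

Thus a CES utility with $\rho\in[-1,1]$ gives a function $\phi$ with exponent $2\rho/(\rho-1)\le1$ and a function $\psi$ with exponent $2\rho/(\rho+1)$. A CES function with nonpositive exponent is geometrically concave, by convexity of log-sum-exp and the power mean inequality. Hence Assumption 1 holds, with $\rho\in[0,1]$ in $\mathcal S$ (substitutes) and $\rho\in[-1,0)$ in $\mathcal C$ (complements).

The class $\mathcal S$ also contains every gross-substitutes index whose unit cost is twice continuously differentiable with positive gradient. Indeed, the Hessian of $\ln P_i(e^\ell)$ then has nonnegative off-diagonal entries and zero row sums, so it is negative semidefinite. Monotonicity and the AM–GM inequality make $\phi_i$ quasiconcave, and homogeneity makes it concave.

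**Communication Model.** The trading graph joins trader $i$ to good $j$ if $j\in J_i$ or $w_{ij}>0$. In one round, each node can send a number along each incident edge. A trader knows her own utility and endowment. All nodes know $\varepsilon\in(0,1/2]$ and a bound $N\ge n+2m$. Each good outputs its price and each trader outputs her bundle. We use exact real arithmetic.

**Parameters.** Set

$$
\kappa=\frac\varepsilon{32},\quad \Lambda=\frac N\kappa,\quad k=\lceil20\log_2\Lambda\rceil,\quad \eta=\frac1{64k},\quad\lambda=\eta\kappa,\quad \xi=\Lambda^{-11},\quad\zeta=\Lambda^{-3}.
$$

Then $\Lambda\ge192$ and $2^{12}\le1/\eta\le\Lambda^2$.

**Dealers and Budgets.** Each good $j$ simulates a *dealer*, an additional trader in $\mathcal S$ with utility $x_j$. In the augmented market, the dealer owns half of good $j$ and all original endowments are halved. Denote the new endowments by $\tilde w$. The budget of a trader or dealer is

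$$B_i(s)=\kappa+(1-\kappa)\sum_j\tilde w_{ij}s_j^2 .$$

Sums over traders include dealers unless stated otherwise. These modifications are internal to the algorithm. Its output satisfies (1) in the original economy.

An *order* $c$ at root prices $\pi$ represents the bundle $c/\pi$, which costs $\langle\pi,c\rangle$. We call $(\pi,c)$ a **$\xi$-pair for trader $i$ with budget $B$** if

$$(1-\xi)B\le\phi_i(\pi)\psi_i(c)\le\langle\pi,c\rangle\le(1+\xi)B. \tag{2}$$

The pair is *exact* if (2) holds with $0$ in place of $\xi$.

**Centralized Algorithm.** Good $j$ keeps a root price $s_j$ and a score $y_{ij}\ge0$ for each $i\in\mathcal S$ with $j\in J_i$. Write $y_j$ for its vector of scores, and let

$$R(y)=\tfrac12\sum_j\|y_j\|_k^2 .$$

The orders of the traders in $\mathcal S$ are $c_{\mathcal S}=\nabla R(y)$. Write $a=\sum_{i\in\mathcal S}c_i$ and $d=\sum_{i\in\mathcal C}c_i$. Starting from $s^0=0$, $y^0=0$ and $a^0=0$, iteration $t$ performs these updates:

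$$
c^t_{\mathcal C}\in\arg\min_{c}\ \frac14\Big\|s^{t-1}+a^{t-1}+\sum_{i\in\mathcal C}c_i\Big\|^2-\sum_{i\in\mathcal C}B_i(s^{t-1})\ln\psi_i(c_i), \tag{3}
$$

$$
s^t=\tfrac12(s^{t-1}+a^{t-1}+d^t),\qquad \hat s^t=2s^t-s^{t-1},\qquad o^t_{ij}=\big[(1-\lambda)y^{t-1}_{ij}-\eta\hat s^t_j\big]_+, \tag{4}
$$

$$
\pi^t\in\arg\min_{\pi}\ \frac1\eta R(o^t+\eta\pi)-\sum_{i\in\mathcal S}B_i(s^t)\ln\phi_i(\pi_i), \tag{5}
$$

$$
y^t=o^t+\eta\pi^t,\qquad c^t_{\mathcal S}=\nabla R(y^t). \tag{6}
$$

The vector $\hat s^t$ is the optimistic price forecast. A score accumulates the difference between a trader's offer $\pi_{ij}$ and this forecast. Problems (3) and (5) couple the whole economy, so they cannot be solved in one local step.

## 4 Decentralized Optimistic Price Adjustment

Both subproblems have the form

$$\min_{z>0}\ \Phi(z)=G(z)-\sum_iB_i\ln h_i(z_i), \tag{7}$$

where $G$ is a sum of one term per good and each $h_i$ is geometrically concave. We solve them approximately by the following procedure.

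> **Algorithm 1: Negotiate**
>
> Start from $z=\mathbf 1$ and repeat $2k^2$ times:
>
> 1. **Quotation.** Each trader sends $z_{ij}$ to good $j$, which replies with $g_{ij}=\partial G(z)/\partial z_{ij}$.
> 2. **Local update.** With $b_{ij}=z_{ij}g_{ij}$, trader $i$ replaces $z_i$ by $z_iv$, where
> $$v\in\arg\min_{v>0}\ \frac1k\sum_jb_{ij}v_j^k-B_i\ln h_i(z_iv).$$
>
> Return $z$.

> **Algorithm 2: DOPA**
>
> 1. Set $T=\lceil3k/\lambda\rceil+1$.
> 2. For $t=1,\dots,T$, perform (3)–(6), using Algorithm 1 for (3) and (5).
> 3. Good $j$ outputs $p_j=(s^T_j)^2$.
> 4. For $j\in J_i$, each original trader sets $\bar x_{ij}=(c^T_{ij}+\zeta)/s^T_j$ if $i\in\mathcal S$, and $\bar x_{ij}=c^T_{ij}/s^T_j$ if $i\in\mathcal C$. She outputs
> $$x_i=e^{-14\kappa}\,\frac{\langle p,w_i\rangle}{\langle p,\bar x_i\rangle}\,\bar x_i .$$

Two comments on the implementation are useful.

- No global sum or normalization is computed. A trader obtains her budget from the prices of the goods she owns, and (4) and (6) are local to each good.
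- If $h_i$ is CES with finite exponent $\tau\le0$, weights $\alpha_j$ and coefficients $\beta_j$, the first-order conditions for the local update give
$$v_j\propto\left(\frac{\alpha_j(\beta_jz_{ij})^\tau}{b_{ij}}\right)^{1/(k-\tau)},\qquad \sum_jb_{ij}v_j^k=B_i. \tag{8}$$
For $\tau=-\infty$, the solution is $v_j\propto1/(\beta_jz_{ij})$, with the same normalization.

**Theorem 1.** *Under Assumption 1, Algorithm 2 outputs an $\varepsilon$-equilibrium after $O(\varepsilon^{-1}\log^4(N/\varepsilon))$ communication rounds.*

With (8), the work of a node in one round is linear in its degree. This gives the following consequence, in which real powers count as arithmetic operations.

**Corollary 1.** *Suppose the traders have CES utilities with arbitrary exponents $\rho_i\in[-1,1]$, and the trading graph has $K$ edges. An $\varepsilon$-equilibrium can be computed with $O(K\varepsilon^{-1}\log^4(N/\varepsilon))$ arithmetic operations and parallel depth $O(\varepsilon^{-1}\log^5(N/\varepsilon))$.*

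**Remark 1 (Exact Demands).** If all original traders are CES with $\rho_i\in[-1,0)$, the output prices have a stronger property: the exact aggregate demand for each good is at most $1+\varepsilon$. We verify this at the end of Appendix A.4.

**Remark 2 (Role of Optimism).** The two groups move at different times, because their subproblems become convex in the logarithms of different variables: orders for $\mathcal C$, and offers for $\mathcal S$. The forecast $2s^t-s^{t-1}$ turns the error caused by this alternation into a telescoping term. This is identity (16) below.

### 4.1 Sketch of the Proof of Theorem 1

We show that the iterates converge linearly to a very small neighborhood of a regularized equilibrium. The neighborhood is small enough to give a relative guarantee for each trader and good. Complete proofs are in Appendix A.

Part (a) of the first lemma is an elementary consequence of polarity. It plays the role that the Minty assumption plays in [1].

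**Lemma 1.** *(a) If $(\pi,c)$ is a $\xi$-pair with budget $B$, and $(\pi',c')$ is an exact pair for the same trader with budget $B'$, then*

$$\langle\pi-\pi',c-c'\rangle\le(\sqrt B-\sqrt{B'})^2+2\xi(B+B').$$

*If both pairs are exact, the last term can be omitted.*

*(b) If $\pi>0$ and $c\ge0$ is nonzero, then $u_i(c/\pi)\ge\psi_i(c)^2/\langle\pi,c\rangle$.*

The next lemma supplies the point to which the iterates are compared.

**Lemma 2.** *There are $s^*,y^*,c^*\ge0$ with $s^*=\sum_ic_i^*$ and $c^*_{\mathcal S}=\nabla R(y^*)$ such that each $(\pi_i^*,c_i^*)$ is an exact pair with budget $B_i^*=B_i(s^*)$, where*

$$\pi^*_{ij}=s^*_j+\kappa y^*_{ij}\quad(i\in\mathcal S),\qquad\pi^*_{ij}=s^*_j\quad(i\in\mathcal C).$$

*Moreover, $\|s^*\|^2\le\sum_iB_i^*\le N$, $\ \|y_j^*\|_k\le s_j^*$, and $s_j^*\ge\kappa$.*

Lemma 3 says that negotiation reproduces the centralized steps to high accuracy.

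**Lemma 3.** *Suppose a call to Algorithm 1 has $G(\mathbf 1)\le2\Lambda^6$ and $\sum_iB_i\le5\Lambda^4$. Let $z$ be its output and $g=\nabla G(z)$. In (3), each $(g_i,z_i)$ is a $\xi$-pair with budget $B_i$. In (5), the same holds for each $(z_i,g_i)$.*

Call iteration $t$ *accurate* if both calls satisfy this conclusion. Explicitly, $(s^t,c_i^t)$ is a $\xi$-pair with budget $B_i(s^{t-1})$ for $i\in\mathcal C$, and $(\pi_i^t,c_i^t)$ is a $\xi$-pair with budget $B_i(s^t)$ for $i\in\mathcal S$.

Let $D(y',y)=R(y')-R(y)-\langle\nabla R(y),y'-y\rangle$, and define

$$e^t=s^t-s^*,\qquad f^t=a^t-a^*,\qquad E_t=\frac{D(y^t,y^*)}\eta,\qquad H_t=\frac{D(y^{t-1},y^t)}\eta .$$

The proof of Lemma 3 needs $o^t\ge0$, which is the reason for the truncation in (4). Let

$$\nu^t_{ij}=\big[\eta\hat s_j^t-(1-\lambda)y^{t-1}_{ij}\big]_+$$

be the amount added by truncation. Its effect can be charged to the movement of the scores.

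**Lemma 4.** *If iteration $t$ is accurate, then $\eta^{-1}\langle\nu^t,c^t_{\mathcal S}\rangle\le\frac12H_t+\xi R(y^t)$.*

Finally, put $\omega_j=\sum_{i\in\mathcal C}\tilde w_{ij}\le\frac12$ and $\|e\|_\omega^2=\sum_j\omega_je_j^2$. Our potential is

$$V_t=\tfrac12\|e^t\|^2+\langle e^t,f^t\rangle+(1-\kappa)\|e^t\|_\omega^2+(1-\lambda)E_t .$$

**Lemma 5.** *For every $t$, we have $\frac14(\|e^t\|^2+E_t)\le V_t\le2(\|e^t\|^2+E_t)$ and $R(y^t)\le N+V_t$. If iteration $t$ is accurate, then*

$$V_t\le(1-\lambda/8)V_{t-1}+17\xi N .$$

## 5 A Matching Lower Bound

For the lower bound, we allow messages of unlimited size, unlimited local computation, and shared or private randomness. Nodes have distinct identifiers and know $n$, $m$ and $\varepsilon$. The algorithm must succeed with probability at least $2/3$ for every assignment of identifiers.

**Theorem 2.** *Let $0<\varepsilon\le1/4$, let $\ell=\lfloor1/(4\varepsilon)\rfloor$, and let $r\ge5$ be an integer. There is a linear exchange economy with $n=m\le2^{3r+1}\ell$ on which every algorithm needs at least $r\ell-1$ rounds to output an $\varepsilon$-equilibrium. In particular, $\Omega(\varepsilon^{-1}\log(\varepsilon n))$ rounds are necessary.*

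In this economy, money flows toward the root of a tree. Prices must therefore grow toward the root, although distant parts of the tree look identical. The proof is in Appendix B. Each trader wants only one good, so the bound applies to every CES exponent.

## 6 Conclusion

The decentralized round complexity of approximate Arrow–Debreu equilibrium is $\tilde\Theta(1/\varepsilon)$ for CES economies with exponents in $[-1,1]$, and more generally under Assumption 1. The upper bound comes from tracking a centralized optimistic method with a few rounds of local negotiation per iteration. We have not determined the best power of the logarithm. The analysis assumes synchronous rounds, real arithmetic and traders who follow the protocol.

## A Proof of Theorem 1

### A.1 Propositions

Besides Brouwer's fixed point theorem, we use two standard facts.

**Proposition 1 (Polarity [27]).** *If $h$ is an index, then $h^\circ$ is an index, $h^{\circ\circ}=h$, and $\langle g,z\rangle\ge h(z)h^\circ(g)$ for all $g,z\ge0$.*

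**Proposition 2 (Uniform convexity [28]).** *Let $k\ge2$ and $q=k/(k-1)$. The functions $\frac12\|\cdot\|_k^2$ and $\frac12\|\cdot\|_q^2$ are differentiable convex conjugates, so their gradients are inverse maps. The second function is $(k-1)^{-1}$-strongly convex with respect to $\|\cdot\|_q$.*

We record some consequences. For $y\ge0$, let $c=\nabla R(y)$ and $M_j=\|y_j\|_k$, and write $c_j=(c_{ij})_{i\in\mathcal S}$. Then

$$c_{ij}=M_j(y_{ij}/M_j)^{k-1},\qquad\|c_j\|_q=M_j,\qquad\langle c_j,y_j\rangle=M_j^2,$$

with $c_j=0$ if $M_j=0$. Use primes for the same quantities at $y'$. The contribution of good $j$ to $D(y',y)$ is

$$D_j(y',y)=\tfrac12M_j'^2+\tfrac12M_j^2-\langle c_j,y'_j\rangle\ge\tfrac12(M_j'-M_j)^2, \tag{9}$$

by Hölder's inequality.

The Bregman divergences of conjugate functions agree after exchanging their arguments. Hence Proposition 2 gives $D_j(y',y)\ge\|c_j-c_j'\|_q^2/(2k)$. Also $\|\cdot\|_1^2\le N^{2/k}\|\cdot\|_q^2\le2\|\cdot\|_q^2$ in dimension at most $N$. Since $\eta=1/(64k)$,

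$$\eta^{-1}D(y',y)\ge16\sum_j\|c_j-c_j'\|_1^2 . \tag{10}$$

### A.2 A Useful Lemma

For an index $h$, a budget $B>0$, and vectors $g>0$ and $z\ge0$ with $h(z)>0$, define

$$\Gamma(z,g)=\sup_{z'>0}\Big\{\langle g,z-z'\rangle+B\ln\frac{h(z')}{h(z)}\Big\}.$$

**Lemma 6.** *If $\Gamma(z,g)\le B\delta^2/4$ for some $\delta\in[0,1/2]$, then*

$$(1-\delta)B\le h(z)h^\circ(g)\le\langle g,z\rangle\le(1+\delta)B .$$

*Proof.* Put $A=\langle g,z\rangle/B$ and $Q=h(z)h^\circ(g)/B$, so that $Q\le A$. Optimizing first over the scale of $z'$ and then over its direction gives $\Gamma(z,g)=B(A-1-\ln Q)$.

Consequently, both $x=A$ and $x=Q$ satisfy $x-1-\ln x\le\delta^2/4$. This function decreases strictly on $(0,1]$ and increases strictly on $[1,\infty)$. It vanishes at $1$ and is at least $\delta^2/3$ at $1\pm\delta$. Thus $|x-1|\le\delta$. ∎

### A.3 Proof of Lemmas

#### A.3.1 Proof of Lemma 1

(a) Proposition 1 and the AM–GM inequality give

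$$\langle\pi,c'\rangle+\langle\pi',c\rangle\ge\phi_i(\pi)\psi_i(c')+\phi_i(\pi')\psi_i(c)\ge2\sqrt{(1-\xi)BB'}\ge2(1-\xi)\sqrt{BB'} .$$

Subtract this from $\langle\pi,c\rangle+\langle\pi',c'\rangle\le(1+\xi)B+B'$, and use $B+2\sqrt{BB'}\le2(B+B')$. For two exact pairs, the same calculation applies with $0$ in place of $\xi$.

(b) For every $s>0$, Cauchy–Schwarz and Proposition 1 give

$$\langle s^2,c/\pi\rangle\,\langle\pi,c\rangle\ge\langle s,c\rangle^2\ge P_i(s^2)\,\psi_i(c)^2 .$$

Divide by $P_i(s^2)$, take the infimum over $s$, and use $u_i=P_i^\circ$. ∎

#### A.3.2 Proof of Lemma 2

Let $\mathcal B=\{B: B_i\ge\kappa\text{ for all }i,\ \sum_iB_i\le N\}$. For $B\in\mathcal B$, minimize

$$\frac12\Big\|\sum_ic_i\Big\|^2+\frac\kappa2\sum_j\big\|(c_{ij})_{i\in\mathcal S}\big\|_q^2-\sum_iB_i\ln\psi_i(c_i)$$

over $c\ge0$. The objective is convex and lower semicontinuous. It is coercive because $\psi_i(c_i)\le\psi_i(\mathbf 1)\|c_i\|_\infty$. Hence a minimizer $c$ exists.

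Set $s=\sum_ic_i$ and $y=(\nabla R)^{-1}(c_{\mathcal S})\ge0$. Each dealer has a positive order, so $s>0$. The gradient of the first two terms is the vector $\pi$ obtained from $s$ and $y$ as in the statement. By optimality, each $c_i$ minimizes $\langle\pi_i,\cdot\rangle-B_i\ln\psi_i(\cdot)$. Lemma 6 with $\delta=0$ shows that $(\pi_i,c_i)$ is an exact pair. In particular,

$$\|s\|^2\le\sum_i\langle\pi_i,c_i\rangle=\sum_iB_i\le N .$$

Consider minimizers for two budget vectors $B$ and $B'$. Monotonicity of $\nabla R$ and Lemma 1(a) give

$$\|s-s'\|^2\le\sum_i\langle\pi_i-\pi_i',c_i-c_i'\rangle\le\sum_i\big(\sqrt{B_i}-\sqrt{B_i'}\big)^2 .$$

Thus $s$ is a well-defined continuous function of $B$. The map $B\mapsto(B_i(s))_i$ sends $\mathcal B$ into itself, since $\sum_iB_i(s)\le\kappa N+(1-\kappa)\|s\|^2\le N$. Brouwer's theorem gives a fixed point, which defines the starred quantities.

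Finally, $\|y_j^*\|_k=\|(c^*_{ij})_{i\in\mathcal S}\|_q\le s_j^*$. For the dealer $i$ of good $j$, this gives

$$\kappa\le B_i^*=\pi^*_{ij}c^*_{ij}\le(1+\kappa)(s_j^*)^2,$$

and therefore $s_j^*\ge\kappa$. ∎

#### A.3.3 Proof of Lemma 3

**A separable upper bound.** In both calls, $G$ is convex and $g=\nabla G(z)>0$ for $z>0$. We claim that, for every $v>0$,

$$G(zv)\le G(z)+\frac1k\sum_{i,j}z_{ij}g_{ij}(v_{ij}^k-1). \tag{11}$$

It suffices to consider one good, whose subscript we omit.

In (3), its term is $\frac14Y^2$, where $Y=Y_0+\sum_iz_i$ and $Y_0\ge0$. Thus $g_i=Y/2$. Jensen's inequality with weights $Y_0/Y$ and $z_i/Y$ gives

$$\frac14\Big(Y_0+\sum_iz_iv_i\Big)^2\le\frac14Y^2+\sum_iz_ig_i\frac{v_i^2-1}2 .$$

Now use $(v^2-1)/2\le(v^k-1)/k$.

In (5), let $y=o+\eta z$ and $M=\|y\|_k$. Since $o\ge0$, Jensen's inequality gives

$$(o_i+\eta z_iv_i)^k\le y_i^k+\eta z_iy_i^{k-1}(v_i^k-1).$$

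Sum over $i$ and apply the tangent bound for the concave function $x^{2/k}$ at $M^k$. This yields

$$\|o+\eta zv\|_k^2\le M^2+\frac{2\eta}k\sum_iz_iM^{2-k}y_i^{k-1}(v_i^k-1).$$

Here $g_i=M^{2-k}y_i^{k-1}$, so division by $2\eta$ proves (11).

**Progress in one step.** Each local minimizer exists, because the affine upper bound in the definition of geometric concavity makes the local objective coercive in $\ln v$. Together, the traders minimize the upper bound on $\Phi(zv)$ supplied by (11).

Let $z^+$ be the next iterate. For any $z'>0$, compare the traders' choice with $v=(z'/z)^{1/k}$. Geometric concavity gives

$$\Phi(z^+)-\Phi(z)\le\frac1k\sum_i\Big(\langle g_i,z_i'-z_i\rangle-B_i\ln\frac{h_i(z_i')}{h_i(z_i)}\Big).$$

Write $\Gamma_i$ for the quantity of Section A.2 evaluated with $h_i$ and $B_i$ at $(z_i,g_i)$. Taking the infimum over $z'$ gives $\Phi(z)-\Phi(z^+)\ge k^{-1}\sum_i\Gamma_i$. Convexity of $G$ gives $\Phi(z)-\inf\Phi\le\sum_i\Gamma_i$. It follows that

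$$\Phi(z^+)-\inf\Phi\le\Big(1-\frac1k\Big)\big(\Phi(z)-\inf\Phi\big),\qquad\sum_i\Gamma_i\le k\big(\Phi(z)-\inf\Phi\big). \tag{12}$$

**The initial gap.** In both calls, $G(z)\ge\frac\eta2\|z\|_\infty^2$. Also $h_i(z_i)\le\|z\|_\infty h_i(\mathbf 1)$. With $\bar B=\sum_iB_i$,

$$\Phi(\mathbf 1)-\Phi(z)\le G(\mathbf 1)+\bar B\ln\|z\|_\infty-\frac\eta2\|z\|_\infty^2\le G(\mathbf 1)+\frac{\bar B^2}{2\eta}\le\Lambda^{11}.$$

No utility coefficient appears in this bound. After $2k^2$ steps, (12) gives

$$\sum_i\Gamma_i\le ke^{-2k}\Lambda^{11}\le\Lambda^{-27}\le\kappa\xi^2/4 .$$

Every $\Gamma_i$ is nonnegative and every $B_i$ is at least $\kappa$. Lemma 6 completes the proof. ∎

#### A.3.4 Proof of Lemma 4

Fix a good and omit its subscript. Write $y=y^t$, $y'=y^{t-1}$, $c=c^t_{\mathcal S}$, $M=\|y\|_k$ and $M'=\|y'\|_k$. By (4), $\hat s^t=a^{t-1}+d^t$, so $0\le\hat s^t\le2s^t$.

Let $i_0$ be the dealer of this good. Since $y_{i_0}\ge\eta\pi^t_{i_0}$ and the iteration is accurate,

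$$M^2\ge c_{i_0}y_{i_0}\ge\eta(1-\xi)B_{i_0}(s^t)\ge\frac\eta4(s^t)^2\ge\frac\eta{16}(\hat s^t)^2 .$$

As $\eta\le2^{-12}$, we obtain

$$M\ge16\eta\hat s^t. \tag{13}$$

Define

$$I=\{i:\nu_i^t>0\},\qquad \theta=\sum_{i\in I}c_i,\qquad\mu=\sum_{i\in I}(y_i/M)^k .$$

For $i\in I$, we have $y_i'\le2\eta\hat s^t$ and $\nu_i^t\le\eta\hat s^t$. The restriction of $c$ to the complement of $I$ has squared $q$-norm $M^2(1-\mu)^{2/q}\le M^2(1-\mu)$. Hölder's inequality and AM–GM therefore give

$$\langle c,y'\rangle\le2\eta\hat s^t\theta+\tfrac12M^2(1-\mu)+\tfrac12M'^2 .$$

By the identity in (9),

$$D_j(y',y)\ge\tfrac12M^2\mu-2\eta\hat s^t\theta .$$

Coordinates with $y_i<M/2$ have $c_i\le2^{1-k}M$. Hence

$$M^2\mu=\sum_{i\in I}c_iy_i\ge\frac M2\big(\theta-N2^{1-k}M\big).$$

Together with (13), these bounds give

$$D_j(y',y)\ge2\eta\hat s^t\theta-N2^{-k-1}M^2\ge2\sum_i\nu_i^tc_i-N2^{-k-1}M^2 .$$

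Sum over goods, divide by $2\eta$, and use $N2^{-k}/\eta\le\xi$. ∎

#### A.3.5 Proof of Lemma 5

**Size of the potential.** By (10), $E_t\ge16\|f^t\|^2$. Therefore

$$|\langle e^t,f^t\rangle|\le\tfrac14\|e^t\|^2+\tfrac1{16}E_t ,$$

which gives both bounds on $V_t$. By (9) and Lemma 2,

$$R(y^t)\le2R(y^*)+2\eta E_t\le N+V_t .$$

For the recursion, we bound the following quantity from above and below:

$$Z=\langle e^t,d^t-d^*\rangle+\sum_{i\in\mathcal S}\langle\pi_i^t-\pi_i^*,c_i^t-c_i^*\rangle .$$

**Upper bound.** The number $\sqrt{B_i(s)}$ is the Euclidean norm of the vector with entries $\sqrt\kappa$ and $\sqrt{(1-\kappa)\tilde w_{ij}}\,s_j$. The triangle inequality gives

$$\big(\sqrt{B_i(s)}-\sqrt{B_i^*}\big)^2\le(1-\kappa)\sum_j\tilde w_{ij}(s_j-s_j^*)^2 .$$

The budgets used in iteration $t$ sum to at most

$$\kappa N+\|s^{t-1}\|^2+\|s^t\|^2\le5N+8V_{t-1}+8V_t .$$

Apply Lemma 1(a) to every trader. Traders in $\mathcal C$ use budgets at $s^{t-1}$, and those in $\mathcal S$ use budgets at $s^t$. Thus

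$$Z\le(1-\kappa)\big(\|e^{t-1}\|_\omega^2+\|e^t\|^2-\|e^t\|_\omega^2\big)+16\xi(N+V_{t-1}+V_t). \tag{14}$$

**Lower bound.** Equations (4) and (6) imply, for $i\in\mathcal S$,

$$\eta(\pi_{ij}^t-\pi_{ij}^*)=\eta(\hat s_j^t-s_j^*)+(1-\lambda)(y_{ij}^t-y_{ij}^{t-1})+\lambda(y_{ij}^t-y_{ij}^*)-\nu_{ij}^t .$$

The definition of $D$ gives

$$\langle y^t-y^{t-1},c^t_{\mathcal S}-c^*_{\mathcal S}\rangle=\eta(E_t-E_{t-1}+H_t),\qquad\langle y^t-y^*,c^t_{\mathcal S}-c^*_{\mathcal S}\rangle\ge\eta E_t .$$

Using $\langle\nu^t,c^*_{\mathcal S}\rangle\ge0$, Lemma 4 and $\lambda\le1/4$, we obtain

$$Z\ge\langle e^t,d^t-d^*\rangle+\langle\hat s^t-s^*,f^t\rangle+E_t-(1-\lambda)E_{t-1}+\tfrac14H_t-\xi(N+V_t). \tag{15}$$

Write $\Delta e=e^t-e^{t-1}$, $\Delta f=f^t-f^{t-1}$ and $Q_t=\frac12\|e^t\|^2+\langle e^t,f^t\rangle$. By (4) and $s^*=a^*+d^*$,

$$\hat s^t-s^*=e^t+\Delta e,\qquad d^t-d^*=e^t+\Delta e-f^{t-1}.$$

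Expanding gives the identity

$$\langle e^t,d^t-d^*\rangle+\langle\hat s^t-s^*,f^t\rangle=\|e^t\|^2+Q_t-Q_{t-1}+\tfrac12\|\Delta e+\Delta f\|^2-\tfrac12\|\Delta f\|^2 . \tag{16}$$

By (10), $H_t\ge16\|\Delta f\|^2$. Thus the term $H_t/4$ in (15) absorbs the last term of (16).

**Combining the bounds.** From (14)–(16),

$$V_t+\kappa\|e^t\|^2+\lambda E_t\le V_{t-1}+17\xi(N+V_{t-1}+V_t).$$

Now $\kappa\|e^t\|^2+\lambda E_t\ge\lambda V_t/2$. Also $17\xi\le\lambda/8$, because $\lambda\ge\Lambda^{-3}$. Hence

$$(1+3\lambda/8)V_t\le(1+\lambda/8)V_{t-1}+17\xi N ,$$

which implies the stated recursion. ∎

### A.4 Main Proof of Theorem 1

There are $T=O(k^2/\varepsilon)$ iterations, each using $O(k^2)$ rounds. This is the claimed round count. It remains to prove (1).

**Step 1: every iteration is accurate.** Initially $\|e^0\|^2\le N$ and $E_0=R(y^*)/\eta\le N/(2\eta)$, so $V_0\le\Lambda^3$. We prove by induction that all iterations are accurate and that

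$$V_t\le(1-\lambda/8)^t\Lambda^3+\frac{136\xi N}\lambda\le\exp(-\lambda t/8)\Lambda^3+\Lambda^{-7}. \tag{17}$$

Suppose this holds through iteration $t-1$. Then $V_{t-1}\le2\Lambda^3$. Lemmas 2 and 5 and inequality (10) show that

$$\|s^{t-1}\|\le\Lambda^2,\qquad\|a^{t-1}\|\le\Lambda^2,\qquad\sqrt{2R(y^{t-1})}\le\Lambda^2 .$$

In the call for (3), the budgets sum to at most $2\Lambda^4$, and

$$G(\mathbf 1)\le\tfrac14(2\Lambda^2+N^{3/2})^2\le2\Lambda^6 .$$

Lemma 3 applies. In particular, $\langle s^t,d^t\rangle\le4\Lambda^4$. Taking the inner product of the price update with $s^t$ gives $2\|s^t\|^2\le2\Lambda^2\|s^t\|+4\Lambda^4$. Thus $\|s^t\|\le2\Lambda^2$.

In the call for (5), the budgets therefore sum to at most $5\Lambda^4$. Since $0\le o^t\le y^{t-1}$ and $\sqrt{2R}$ is a monotone norm,

$$G(\mathbf 1)\le\frac{(\Lambda^2+\eta N^{3/2})^2}{2\eta}\le2\Lambda^6 .$$

Lemma 3 applies again, so iteration $t$ is accurate. Lemma 5 now gives (17).

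**Step 2: the final iterates are close to the reference point.** For $t\in\{T-1,T\}$, we have $\lambda t/8\ge3k/8\ge10\ln\Lambda$. Hence $\|e^t\|^2+E_t\le8\Lambda^{-7}\le\zeta^2$. By (10), every coordinate of

$$s^t-s^*,\qquad a^t-a^*,\qquad c^t_{\mathcal S}-c^*_{\mathcal S}$$

has absolute value at most $\zeta$. Since $s_j^*\ge\kappa$, we also have $|\ln(s_j^t/s_j^*)|\le\kappa$ for these two values of $t$. Equation (4) gives $|d_j^T-d_j^*|\le4\zeta$.

Below we use $2N\zeta\le\kappa^2$ and $\|s^*\|_1\le N$.

**Step 3: the bundles are nearly optimal.** Let $i\in\mathcal S$ be an original trader. We have $s_j^*\le\pi_{ij}^*\le(1+\kappa)s_j^*$. Therefore $\bar x_i\ge e^{-\kappa}c_i^*/\pi_i^*$ and $\phi_i(\pi_i^*)^2\le e^{4\kappa}P_i(p)$. Lemma 1(b) gives

$$P_i(p)u_i(\bar x_i)\ge e^{-\kappa}P_i(p)\frac{B_i^*}{\phi_i(\pi_i^*)^2}\ge e^{-5\kappa}B_i^* .$$

On the other hand, since $B_i^*\ge\kappa$,

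$$\langle p,\bar x_i\rangle\le e^\kappa\sum_{j\in J_i}s_j^*(c_{ij}^*+2\zeta)\le e^\kappa(B_i^*+\kappa^2)\le e^{2\kappa}B_i^* .$$

For $i\in\mathcal C$, Lemma 1(b) and accuracy of iteration $T$ give

$$\frac{P_i(p)u_i(\bar x_i)}{\langle p,\bar x_i\rangle}\ge\Big(\frac{1-\xi}{1+\xi}\Big)^2\ge e^{-\kappa},\qquad\langle p,\bar x_i\rangle\ge(1-\xi)B_i(s^{T-1})\ge e^{-3\kappa}B_i^* .$$

Recall that $\langle p,\bar x_i\rangle\ge P_i(p)u_i(\bar x_i)$. Every original trader consequently satisfies

$$P_i(p)u_i(\bar x_i)\ge e^{-7\kappa}\langle p,\bar x_i\rangle,\qquad\langle p,\bar x_i\rangle\ge e^{-5\kappa}B_i^*. \tag{18}$$

Her output costs $e^{-14\kappa}\langle p,w_i\rangle$, so it is affordable. Its utility is

$$u_i(x_i)\ge e^{-21\kappa}\frac{\langle p,w_i\rangle}{P_i(p)}\ge(1-\varepsilon)\frac{\langle p,w_i\rangle}{P_i(p)} .$$

**Step 4: no good is oversold.** The dealer $i_0$ of good $j$ satisfies

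$$\frac{c_{i_0j}^*}{s_j^*}=\frac{B_{i_0}^*}{\pi_{i_0j}^*s_j^*}\ge\frac{1-\kappa}{2(1+\kappa)}\ge\frac12-\k\!\!\!\!\!\phantom{a}$$

that is, $c^*_{i_0j}\ge(\tfrac12-\kappa)s_j^*$. By Step 2 and $2n+4\le2N$, summing over original traders gives

$$\sum_i\bar x_{ij}\le e^\kappa\,\frac{s_j^*-c_{i_0j}^*+2N\zeta}{s_j^*}\le e^\kappa\Big(\frac12+2\kappa\Big)\le\frac12e^{5\kappa}.$$

For an original trader, $w_i=2\tilde w_i$, and hence

$$\langle p,w_i\rangle\le\frac{2e^{2\kappa}}{1-\kappa}B_i^*\le2e^{4\kappa}B_i^*. \tag{19}$$

Equations (18) and (19) give $x_i\le2e^{-5\kappa}\bar x_i$. Therefore $\sum_ix_{ij}\le1$, which completes the proof. ∎

**Verification of Remark 1.** Put $\sigma=1/(1-\rho_i)\in[1/2,1)$. The unique demand of trader $i$ at prices $p$ and budget $B$ has the form

$$x_j=B\,\frac{\gamma_jp_j^{-\sigma}}{\sum_l\gamma_lp_l^{1-\sigma}}$$

for positive constants $\gamma_j$. By Lemma 1(b), her demand at prices $(s^*)^2$ and budget $B_i^*$ is $c_i^*/s^*$. The output prices differ from $(s^*)^2$ by factors of at most $e^{2\kappa}$. Together with (19), this bounds her exact demand by $2e^{6\kappa}c_i^*/s^*$. The total demand for a good is thus at most $2e^{6\kappa}(\frac12+\kappa)\le e^{8\kappa}\le1+\varepsilon$. ∎

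## B Proof of Theorem 2

Take a complete binary tree of depth $3r$ and replace each edge by a path of $\ell$ edges. The resulting tree has at most $2^{3r+1}\ell$ vertices. For each vertex, create one good and one trader who owns it. This trader wants only the good at the parent vertex. The trader at the root wants her own good.

In an $\varepsilon$-equilibrium, the trader at a child $v$ of $u$ receives at least $(1-\varepsilon)p_v/p_u$ units of good $u$. Feasibility implies

$$p_u\ge(1-\varepsilon)\sum_{v\text{ child of }u}p_v .$$

Fix a branching vertex $u$ at depth $r$ of the original tree. Let $U$ be the set of its $2^r$ descendants at original depth $2r$. Iterating the inequality and using $(1-\varepsilon)^\ell\ge3/4$ gives

$$p_u\ge(3/4)^r\sum_{v\in U}p_v .$$

Whenever the algorithm succeeds, at most a $(2/3)^r$ fraction of the vertices $v\in U$ therefore have $p_v\ge p_u$. Assign identifiers uniformly at random. Since the failure probability is at most $1/3$ and $r\ge5$,

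$$\frac1{|U|}\sum_{v\in U}\Pr[p_v\ge p_u]\le\frac13+\Big(\frac23\Big)^r<\frac12 . \tag{20}$$

Suppose the algorithm uses $t$ rounds, with $t+1<r\ell$. A node's output is determined by the shared randomness and by the data, identifiers and private randomness within distance $t+1$ in the trading graph.

In that graph, the goods $u$ and $v\in U$ are at distance $2r\ell$. Both are at distance at least $2r\ell$ from the root and the leaves. Their neighborhoods of radius $t+1$ are therefore disjoint and isomorphic, including all ownership and utility data.

Exchanging identifiers and private randomness along this isomorphism preserves their joint distribution and exchanges $p_u$ with $p_v$. Hence $\Pr[p_v\ge p_u]\ge1/2$ for every $v\in U$, contradicting (20). Thus $t\ge r\ell-1$. ∎
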